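\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{question}{Question}

\newcommand{\partn}[1]{\par\smallskip\noindent\textbf{#1.}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\bA{\mathbf{A}}
\def\bB{\mathbf{B}}
\def\bG{\mathbf{G}}
\def\bN{\mathbf{N}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cW{\mathcal{W}}
\def\sA{\mathscr{A}}
\def\sQ{\mathscr{Q}}
\def\eps{\varepsilon}
\def\ov{\overline}
\DeclareMathOperator\Jac{Jac}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\interior{interior}

\begin{document}
\title{Wild singular attractors in dimension four}
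\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $C^1$ robust singular attractors containing a wild hyperbolic set on every manifold of dimension at least~$4$. This bound on the dimension is optimal. For every vector field in a $C^1$ open set, the attractor is topologically mixing, contains singularities of different indices, and is the closure of its periodic orbits of each of two different indices. For every $C^2$ vector field in this set it carries a unique physical measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}
The Lorenz attractor~\cite{L,ABS,GW,Tu} shows that a singularity and regular orbits can belong to the same transitive attractor for a whole open set of vector fields. In dimension three, Morales, Pacifico and Pujals~\cite{MPP} proved that all such \emph{robust singular attractors} share the weak hyperbolic structure of the Lorenz attractor. In particular they contain no \emph{wild hyperbolic set} in the sense of Newhouse~\cite{N}, that is, no hyperbolic set with a persistent tangency between its stable and unstable manifolds.

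Bam\'on, Kiwi and Rivera-Letelier~\cite{BKR} showed that this fails from dimension five on. They found a $C^1$ open set of vector fields whose $C^2$ elements have a singular attractor with a singularity of Morse index~$2$ and a wild hyperbolic set. For generic elements, the periodic orbits of index~$1$ and those of index~$2$ are dense in the attractor. They announced transitivity for all $C^1$ elements, and asked whether there is a physical measure.

In dimension four, only weaker forms of attraction and recurrence had been obtained. The wild spiral attractor of Turaev and Shil'nikov~\cite{TS1} and the example of Li, Yang, Yang and Zheng~\cite{LYYZ} are Lyapunov stable chain recurrence classes that are not known to be isolated or transitive. Bonatti, Li and Yang~\cite{BLY} constructed an attracting set with singularities of different indices that is robustly \emph{chain} transitive. Recently Arbieto, Britto, Morales and Rego~\cite{ABMR} gave $C^1$ robustly transitive singular attractors that are not sectional hyperbolic, again in dimension at least five. They left open whether such an attractor, wild or not, exists in dimension four.

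In this article we settle the four dimensional case, and strengthen the conclusions in every dimension.

\begin{maintheorem}
Let $n\ge4$ and $2\le d\le n-2$. On every manifold of dimension~$n$ there is a non-empty $C^1$ open set $\cO$ of vector fields such that every $X\in\cO$ has a topologically mixing singular attractor $\Lambda_X$ with the following properties.
\begin{enumerate}
\item[1.] The singularities in $\Lambda_X$ are hyperbolic, and each of the Morse indices $1,\ldots,d$ occurs among them.
\item[2.] There is a wild hyperbolic set in $\Lambda_X$.
\item[3.] The hyperbolic periodic orbits of Morse index~$1$ are dense in $\Lambda_X$, and so are those of Morse index~$d$. For $X$ in a residual subset of $\cO$ the same holds for each index in between.
\item[4.] If $X$ is of class $C^2$, then $\Lambda_X$ carries a unique physical measure. It is an ergodic hyperbolic SRB measure with support $\Lambda_X$, and its basin contains Lebesgue almost every point attracted to $\Lambda_X$.
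\end{enumerate}
\end{maintheorem}

\begin{remark}
The case $d=2$ gives the conclusions of the Main Theorem of~\cite{BKR} in the optimal range $n\ge 4$, with neither the $C^2$ hypothesis nor the genericity hypothesis. Since $\Lambda_X$ has periodic orbits of different indices, it is not sectional hyperbolic. So the case $n=4$ solves the problem left open in~\cite{ABMR}. Part~1 gives a robustly transitive counterpart of the example in~\cite{BLY}.
\end{remark}

\subsection{Strategy of the proof}
The attractors in~\cite{BKR} and~\cite{ABMR} are built on solenoids, which need two strongly contracting directions. In dimension four we can afford only one. We use a cross section $\T^d\times[-1,1]^{n-1-d}$ and expand the coordinates of the torus one at a time. At each step the section is cut open by the stable manifold of a torus of singularities, stretched, and rolled up as a spiral. One contracting direction is enough to separate the turns of a spiral. The resulting leaf space transformation is a product of Lorenz maps of the circle, with a very large number of branches. We alter a bounded number of these branches to create blenders and folds. A final perturbation breaks each torus of singularities into hyperbolic singularities of indices $1,\ldots,d$.

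For a nearby $C^1$ vector field the leaf space has no useful differentiable structure, and the return map is neither continuous nor expanding across the leaves. We therefore compare pairs of orbits of the flow directly. The outcome is a countable partition of the section satisfying a single summability condition, inequality~\eqref{e-sum} below. By a volume estimate, this inequality implies that a certain stable manifold is dense. By an entropy estimate, it also implies that the measures describing typical orbits are hyperbolic. Neither argument needs bounded distortion.

\subsection{Notes and references}
Two features of our proof follow~\cite{BKR}. The flow is assembled from passages near singularities and isotopies, and transitivity is deduced from the density of the invariant manifolds of one fixed point. Lorenz attractors over maps of the circle are studied in~\cite{BBP}, periodically forced Lorenz flows in~\cite{TS2}, and Lorenz attractors over expanding maps of tori in~\cite{BPV}.

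Local modifications of a hyperbolic map of the kind used here go back to Ma\~n\'e~\cite{M}. Playing volume expansion against the number of bad itineraries is an idea of Bonatti and Viana~\cite{BV}. Blenders are due to Bonatti and D\'{\i}az~\cite{BD1}, and Subsection~\ref{ss-folds} is a version of their folding manifold argument~\cite{BD2}; compare the curved arcs of~\cite{BKR}. Mixing comes from the failure of joint integrability of the strong foliations, as it does for hyperbolic attractors~\cite{FMT}. Part~4 relies on the entropy inequality of~\cite{CCE,CYZ}.

Our attractors have several singularities, and we prove nothing about the particular flows of~\cite{BKR} or~\cite{TS1}. When $d\ge3$ we also leave the following open.

\begin{question}
Are the periodic orbits of each index $1<j<d$ dense in $\Lambda_X$ for every $X\in\cO$?
\end{question}

\section{Statement of results}\label{s-statements}

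\subsection{Terminology and notation}
The flow of $X$ is denoted by $X^t$. An \emph{attracting set} is a set $\bigcap_{t\ge0}X^t(\bA)$, where $\bA$ is compact and $X^t(\bA)\subset\interior(\bA)$ for all large~$t$. An \emph{attractor} is a transitive attracting set. The \emph{Morse index} of a hyperbolic singularity or periodic orbit is the number of its expanding eigenvalues or multipliers. The \emph{homoclinic class} of a hyperbolic periodic orbit is the closure of its transversal homoclinic points. Hyperbolic periodic orbits of the same index are dense in it. The \emph{basin} of an invariant probability measure is the set of points whose forward time averages converge to it. The measure is \emph{physical} if its basin has positive volume.

Fix $n$ and $d$ as in the Main Theorem and put
$$
m=n-1-d\ge1,\qquad \mu=\tfrac1{8n},\qquad \T=\R/\Z,\qquad I=[-1,1]^m,\qquad \Sigma=\T^d\times I.
$$
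We write $z=(x,y)$ for a point of $\Sigma$, put $\pi(z)=x$, and call the sets $\{x\}\times I$ \emph{fibers}. On $\R^k$ we denote by $|\cdot|$ the maximum norm, by $\|\cdot\|$ the Euclidean norm, and by $e_1,\ldots,e_k$ the canonical basis. The distance induced by $|\cdot|$ on $\T^d$ is written $|x-x'|$. The cube $\Omega=(-\frac12,\frac12)^d$ is also regarded as a subset of $\T^d$.

\subsection{The model}
In Section~\ref{s-map} we define a volume expanding local diffeomorphism $F:\Omega\to\T^d$. In Section~\ref{s-flow} we realize it as a leaf space transformation.

\begin{theorem}\label{t-model}
There are a smooth vector field $X_0$ on $\T^{d+1}\times\R^m$, a compact set $\bA$ and a cross section $\Sigma\subset\bA$, such that the first return map to $\Sigma$ is a skew product over $F$. For every $X$ close to $X_0$ the following hold.
\begin{enumerate}
\item[1.] The set $\Lambda_X=\bigcap_{t\ge0}X^t(\bA)$ is an attracting set.
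\item[2.] Over $\Lambda_X$ there is a dominated splitting $E^s\oplus E^{cu}$ with $\dim E^s=m$. The flow uniformly contracts $E^s$ and uniformly expands volume in $E^{cu}$.
\end{enumerate}
\end{theorem}

Here and below, ``close to $X_0$'' refers to a $C^1$ neighborhood of $X_0$ over a compact neighborhood of $\bA$. We will reduce it finitely many times.

\subsection{Dynamics of vector fields near $X_0$}
Let $P=P_X$ be the first return map of $X$ to $\Sigma$. It will have a hyperbolic fixed point $p$ of index $d$. For each $1\le j\le d-1$ it will also have a horseshoe $K_j$ of index $j$, containing a fixed point $q_j$. The next four theorems are proved in Sections~\ref{s-topological}, \ref{s-wild}, \ref{s-periodic} and~\ref{s-physical}, respectively.

\begin{theorem}[Robust mixing]\label{t-mixing}
Every neighborhood of $X_0$ contains a non-empty $C^1$ open set $\cO$ with the following property. For every $X\in\cO$ the set $\Lambda_X$ is the homoclinic class of the orbit of $p$, and it is topologically mixing. Its singularities are hyperbolic, and the set of their indices is $\{1,\ldots,d\}$.
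\end{theorem}

\begin{theorem}[Robust tangencies]\label{t-wild}
For every $X$ close to $X_0$, the stable manifold of $q_{d-1}$ has a non-transversal intersection with the unstable manifold of a point of $K_{d-1}$. Thus the suspension of $K_{d-1}$ is a wild hyperbolic set.
\end{theorem}

\begin{theorem}[Periodic orbits]\label{t-periodic}
For every $X\in\cO$ the set $\Lambda_X$ is the homoclinic class of the orbit of $q_1$. For $X$ in a residual subset of $\cO$ and each $1\le j\le d$, the hyperbolic periodic orbits of index $j$ are dense in $\Lambda_X$.
\end{theorem}

\begin{theorem}[Physical measure]\label{t-physical}
For every $X\in\cO$ of class $C^2$ there is an ergodic hyperbolic SRB measure with support $\Lambda_X$ whose basin contains Lebesgue almost every point of $\bA$.
\end{theorem}

The torus $\T^{d+1}$ embeds in $\R^{d+2}$ as a hypersurface. As $m\ge1$, it follows that $\T^{d+1}\times\R^m$ is diffeomorphic to an open subset of $\R^n$, and hence of any manifold of dimension $n$. So these theorems imply the Main Theorem.

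\section{The leaf space transformation}\label{s-map}
The map $F$ depends on a large integer $N$, and on a number $\delta\in(0,1/N)$ that is small in terms of $N$.

\subsection{A product of Lorenz maps}
For $1\le i\le d$ put $N_i=N+d-i$, and let $\bN$ be the diagonal matrix with entries $N_1>\cdots>N_d$. Choose an odd smooth diffeomorphism
$$
f_i:(-\tfrac12,\tfrac12)\to(-N_i-\tfrac12,N_i+\tfrac12)
$$
such that $f_i'\ge N_i$, such that $f_i(t)=N_it$ for $|t|\le\frac14$, and such that $f_i(t)=N_i+\frac12-(\frac12-t)^\mu$ for $t$ near $\frac12$. Define $F_0:\Omega\to\T^d$ by
$$
F_0(x)=(f_1(x_1),\ldots,f_d(x_d))\bmod\Z^d.
$$
The components of $F_0^{-1}(\Omega)$ will be called \emph{cells}. There are at most $(3N)^d$ of them, and each is mapped diffeomorphically onto $\Omega$.

Let $k_0=\sum_{j=1}^{d-1}(3^{d-j}+1)$. For $0\le k\le k_0$, the cell $Q_k$ with center $c=ke_1/N_1$ lies in $\{|x|<\frac1{10}\}$ when $N$ is large, and on it $F_0(x)=\bN(x-c)$. We obtain $F$ by changing $F_0$ on a compact subset of each of $Q_1,\ldots,Q_{k_0}$. In particular $F(x)=\bN x$ on $Q_0$ and, modulo $\Z^d$, on $[\frac18,\frac14]^d$.

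\subsection{The modified cells}\label{ss-modified}
Fix $1\le j\le d-1$. Write $x=(x^+,x^-)\in\R^j\times\R^{d-j}$, and let $\bN^\pm$ be the corresponding blocks of $\bN$. To $j$ we assign one \emph{blender cell} for each $b\in\{-1,0,1\}^{d-j}$, and one \emph{bending cell}.

On the blender cell of $(j,b)$, with center $c$, put
$$
F(x)=F_0(x)+\chi_1\big(\bN^+(x^+-c^+)\big)\,\chi_2(x^-/\delta)\,\big(0,\ \tfrac34x^-+\delta b-\bN^-x^-\big).
$$
Here $\chi_1$ and $\chi_2$ are smooth, compactly supported, and take values in $[0,1]$. The function $\chi_1$ is supported in $(-\frac12,\frac12)^j$ and equals $1$ near $[-\frac13,\frac13]^j$. The function $\chi_2$ equals $1$ on $[-6,6]^{d-j}$, and is a logarithmic cut-off so slow that
$\|\tfrac34\xi+b-\bN^-\xi\|\,\|\nabla\chi_2(\xi)\|\le\tfrac14$ for all $\xi$.

The matrix $DF$ is block triangular. Its diagonal blocks are $\bN^+$ and a matrix whose symmetric part is at least $\frac12$. The remaining block tends to $0$ with $\delta$. Thus $F$ is a diffeomorphism of the cell onto $\Omega$. This remains true if the correction term is multiplied by any $t\in[0,1]$. We have
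\begin{equation}\label{e-affine}
F(x)=\big(\bN^+(x^+-c^+),\ \tfrac34x^-+\delta b\big)
\end{equation}
on a neighborhood of
$$
R_{j,b}=\{|\bN^+(x^+-c^+)|\le\tfrac13,\ |x^-|\le5\delta\}.
$$
Let $\bar q_j$ be the fixed point of $F$ in $R_{j,0}$. It lies on the first coordinate axis.

Next consider the spherical cap of dimension $d-j$
$$
\Gamma^0_j=\{\xi\in\R^d\mid \xi_i=0\text{ for }i<j,\ \|\xi\|=\tfrac12,\ \xi_d\ge-\tfrac14\}.
$$
By the disc theorem there is an isotopy of $\R^d$, supported in the unit ball, from the identity to a diffeomorphism $\Phi_j$ that maps $\Gamma_j^0$ into $\{\xi^+=0\}$. We choose it independently of $N$. Let $a_j$ be the preimage of $\bar q_j$ by $F_0$ in the bending cell; it also lies on the first axis. On this cell define $F$ by
$$
F\big(a_j+\tfrac{\delta}{2N}\xi\big)=\bar q_j+\tfrac{\delta}{2N}\bN\Phi_j(\xi).
$$
Then the cap $\Gamma_j=a_j+\frac\delta{2N}\Gamma^0_j$ satisfies
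\begin{equation}\label{e-cap}
F(\Gamma_j)\subset\{x^+=\bar q_j^{\,+},\ |x^-|\le\delta\}.
\end{equation}

By construction $F=F_0\circ\psi$, where $\psi$ is a diffeomorphism of $\T^d$ that is isotopic to the identity and has compact support in $Q_1\cup\cdots\cup Q_{k_0}$.

\subsection{The choice of $N$}
Outside the support of $\psi$ we have $|DF^{-1}|\le1/N$ and $\det DF\ge N^d$. Moreover there is $C_0\ge1$, \emph{depending only on $d$}, such that for $\delta$ small we have
\begin{equation}\label{e-C0}
|DF^{-1}|\le C_0\quad\text{and}\quad\det DF\ge N/C_0\qquad\text{on }\Omega.
\end{equation}
Put $(L_Q,J_Q)=(2C_0,N/(2C_0))$ for a modified cell $Q$, and $(L_Q,J_Q)=(2/N,N^d/2)$ for the other cells. Put also $\Xi(L)=(3\max\{1,L\})^{n-1}$. We fix $N>C_0$ so large that
\begin{equation}\label{e-N}
2^d\sum_Q J_Q^{-1}L_Q^{1/8}\,\Xi(L_Q)\le\tfrac14,
\end{equation}
and then we fix $\delta$. This is possible because the modified cells contribute $O(N^{-1})$ to the sum, and the others $O(N^{-1/8})$.

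\begin{lemma}\label{l-preimages}
The iterated preimages of $0$ by $F$ are dense in $\T^d$.
\end{lemma}
\begin{proof}
The set of points that visit given cells $Q^1,\ldots,Q^k$ in this order is mapped by $F^k$ diffeomorphically onto $\Omega$. So it contains an iterated preimage of $0$, its volume is at most $\prod J_{Q^i}^{-1}$, and its diameter is at most $\prod L_{Q^i}$. For each $k$, almost every $x$ lies in such a set; let $d_k(x)$ be its diameter. By~\eqref{e-N} we have $\int d_k^{1/8}\,dx\le4^{-k}$. Hence $d_k\to0$ almost everywhere.
\end{proof}

\section{The vector field $X_0$}\label{s-flow}
In this section we prove Theorem~\ref{t-model}. Fix $\beta>0$ such that $8N\beta<1$ and $4\beta\max\{C_0,\Lip(\psi^{-1})\}\le1$.

\subsection{Cutting the circle}
On $[-2,2]\times\T\times\R^m$ use coordinates $(s,x,y)$, and put $u=x-\frac12\in\T$. Choose smooth functions as follows.
\begin{itemize}
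\item $\chi:[-2,2]\to[0,1]$ equals $1$ on $[-1,1]$ and vanishes near $\pm2$.
\item $\alpha_1:\T\to[0,1]$ vanishes for $|u|\le\frac14$, and $\alpha_1(\frac12)=1$.
\item $\alpha_2:\T\to\R$ equals $u$ for $|u|\le\frac14$, and has the sign of $u$ for $0<|u|<\frac12$.
\end{itemize}
Consider the vector field
$$
\dot s=\chi(s)(\alpha_1(u)-\mu s)+1-\chi(s),\qquad \dot u=\chi(s)\alpha_2(u),\qquad \dot y=-2\chi(s)y.
$$
On the box $B=\{|s|\le1,\ |u|\le\frac14,\ y\in I\}$ it is linear:
\begin{equation}\label{e-linear}
\dot s=-\mu s,\qquad\dot u=u,\qquad\dot y=-2y.
\end{equation}
It points strictly outward on the \emph{exit faces} $u=\pm\frac14$, and strictly inward on the other faces. For some $r_0>0$, the orbits that start at $s=-2$ with $|u|\le r_0$ and $y\in I$ enter $B$ through the interior of the \emph{entry face} $s=-1$.

Every orbit with $u\ne0$ reaches $s=2$. Otherwise, as $|u|$ is non-decreasing, each point of its limit set would satisfy $\chi(s)=0$ or $u=\frac12$. In both cases $\dot s>0$, and this cannot hold throughout a compact invariant set. By compactness, all the orbits that reach $s=2$ from $B$ or from $\{-2\}\times\T\times I$ do so in $J\times I$, for some compact interval $J\subset(-\frac12,\frac12)$ of the coordinate $x$.

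The transition from $s=-2$ to $s=2$ has the form $(x,y)\mapsto(g(x),\lambda(x)y)$. Here $0<\lambda\le1$, and $g$ is an increasing diffeomorphism of $(-\frac12,\frac12)$ onto a subinterval of $J$. The passage through $B$ is given by
$$
(-1,u,y)\mapsto(-|4u|^\mu,\pm\tfrac14,|4u|^2y).
$$
So on each side of $u=0$ the function $g$ is a smooth function of $|u|^\mu$, with non-zero derivative at $0$. Likewise $\lambda$ is the product of $u^2$ and a smooth function of $|u|^\mu$, so it is Lipschitz.

\subsection{Rolling up}
Fix $i$. By the form of $f_i$ near $\pm\frac12$, the map $f_i\circ g^{-1}$ extends to a smooth map $\eta:J\to(-2N,2N)$ with $\eta'>0$. The map
$$
J\times I\to\T\times\R^m,\qquad(x,y)\mapsto\Big(\eta(x)\bmod1,\ \frac{\eta(x)}{4N}e_1+\beta y\Big)
$$
is injective because $2\beta<1/(4N)$. It is an orientation preserving embedding of a box, so it extends to a diffeomorphism that is isotopic to the identity with compact support. We suspend such an isotopy over $2\le s\le3$, taking it constant near the endpoints. The result is a vector field on $[-2,3]\times\T\times\R^m$ that equals $\partial_s$ near both ends. Its transition map is
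\begin{equation}\label{e-transition}
(x,y)\mapsto\Big(f_i(x)\bmod1,\ \frac{f_i(x)}{4N}e_1+\beta\lambda(x)y\Big).
\end{equation}

\subsection{Assembling the pieces}
The \emph{$i$-th piece} is $[-2,3]\times\T^d\times\R^m$, with the vector field just defined acting on $(s,x_i,y)$. The remaining coordinates of $x$, denoted by $w\in\T^{d-1}$, stay constant. Let $B_i=B\times\T^{d-1}$ be its \emph{box}. It contains the torus of singularities $\{s=u=0,\ y=0\}$. The \emph{$0$-th piece} is the suspension of an isotopy of the form $(\psi_s(x),\beta_sy)$ from the identity to $(\psi(x),\beta y)$.

Gluing the pieces $0,1,\ldots,d$ cyclically, we obtain a smooth vector field $X_0$ on $\T^{d+1}\times\R^m$. Let $\Sigma_i$ be the copy of $\T^d\times I$ at the beginning of the $i$-th piece, and identify $\Sigma$ with $\Sigma_0=\Sigma_{d+1}$. Let $\bA$ be the union of the forward orbits of all the sets $\Sigma_i$ and $B_i$. It is a finite union of boxes and compact flow tubes, so it is compact.

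For $X$ close to $X_0$ let $T_i$ be the transition map from $\Sigma_i$ to $\Sigma_{i+1}$, and let $\tau_i$ be the transition time. Then $P=T_d\circ\cdots\circ T_0$. We denote the return time by $\tau$. For $X_0$, the map $P$ is a skew product over $F$ that contracts fibers by a factor at most~$\beta$.

\begin{lemma}\label{l-orbits}
For $X$ close to $X_0$ the following properties hold.
\begin{enumerate}
\item[1.] For all large $t$ we have $X^t(\bA)\subset\interior(\bA)$.
\item[2.] The maps $T_i$ and $P$ take values in $\{|y|\le\frac45\}$. Their domains are open, and the sets $\{\tau\le k\}$ are compact.
\item[3.] An orbit segment that starts in $\bA$ and does not cross $\Sigma$ spends a uniformly bounded time outside the boxes. A forward or backward half orbit in $\Lambda_X$ that avoids $\Sigma$ eventually stays in one box.
\end{enumerate}
\end{lemma}
\begin{proof}
For $X_0$ the set $\bA$ is forward invariant. Each orbit in $\bA$ either converges to a singularity in the interior of a box, or crosses the interior of some $\Sigma_i$. In both cases it enters $\interior(\bA)$. By compactness there is $t_0$ such that $X_0^t(\bA)\subset\interior(\bA)$ for $t\in[t_0,2t_0]$. This persists under perturbation and gives part~1.

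The following facts hold for $X_0$ with bounded times, and they persist by compactness and transversality. A point of $\bA$ reaches the interior of a section or of a box. A point of $\Sigma_0$ reaches $\Sigma_1$. For $i\ge1$, a point of $\Sigma_i$ enters $B_i$ if $|u|\le r_0$, and reaches $\Sigma_{i+1}$ if $|u|\ge r_0$. An orbit can leave $B_i$ only through an exit face, and from there it reaches $\Sigma_{i+1}$. For $X_0$ all transitions end in $\{|y|\le\frac34\}$. Parts~2 and~3 follow, since each exit from a box is followed by a definite time outside the boxes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-model}]
Only part~2 remains. It is an open property and $\Lambda_X$ varies upper semicontinuously, so we may assume that $X=X_0$. The $y$-directions, transported by the flow along the isotopies, form a continuous invariant bundle $E^s$ over $\Lambda_{X_0}$. We claim that for every ergodic measure:
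\begin{itemize}
\item the Lyapunov exponents on $E^s$ are negative;
\item they are smaller than the exponents on the quotient bundle by $E^s$;
\item the exponents on the quotient bundle have positive sum.
\end{itemize}
If typical orbits avoid $\Sigma$, then the measure sits on a singularity by Lemma~\ref{l-orbits}. The exponent on $E^s$ is then $-2$, and those on the quotient are $1,-\mu,0,\ldots,0$. Otherwise, each return contracts $E^s$ by a factor at most $\beta<1/C_0$. On the quotient we have the zero exponent of the flow direction, and the exponents given by $DF$ at each return. So the claim follows from~\eqref{e-C0}.

A continuous subadditive cocycle over a compact set whose growth rate is negative for every ergodic measure has uniformly negative growth rate~\cite{S}. So the three assertions hold uniformly. The graph transform then provides an invariant complement $E^{cu}$ with the required properties.
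\end{proof}

Note that $X$ is tangent to $E^{cu}$, because its $E^s$ component is bounded and invariant.

\section{The first return map}\label{s-return}
The purpose of this section is to prove Proposition~\ref{p-partition}. The letter $C$ denotes constants that may depend on $X_0$ and on the number $\kappa$ below, but not on $X$.

\subsection{Horizontal pairs}
For a small $\kappa>0$ we use on the sections the norm $|(v,v')|=\max\{|v|,\kappa|v'|\}$ of $\R^d\times\R^m$, and the associated distance. A vector $(v,v')$ is \emph{horizontal} if $\kappa|v'|\le|v|$. A pair of points $z,z'$ is \emph{horizontal} if $\kappa|y-y'|\le|x-x'|$.

A \emph{horizontal disc} of radius $r\le\frac14$ is a $C^1$ graph over a cube $\{|x-x_0|<r\}$ whose tangent vectors are horizontal. Its \emph{center} is its point over $x_0$. A \emph{vertical disc} is a $C^1$ graph $x=\gamma(y)$ over all of $I$ with no non-zero horizontal tangent vector. Its diameter is at most $2\kappa$. If it lies over the base of a horizontal disc, then the two discs meet in exactly one point, by the contraction principle. The intersection is transversal.

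For $X_0$, each of the maps $T_i$ and $P$ has the form $(G(x),H(x,y))$. By~\eqref{e-transition}, $H$ is Lipschitz as a function of $y$ and of the lift of $G(x)$ to $\R^d$. We fix $\kappa\le\delta/100$ so small that the following hold for $X_0$.
\begin{enumerate}
\item[(a)] The Lipschitz constant of $\kappa H$ with respect to the lift of $G(x)$ is at most $\frac14$.
\item[(b)] The transition from an exit face of $B_i$ to $\Sigma_{i+1}$ sends into the interior of the horizontal cone every non-zero vector whose $y$-component is not longer than its $(s,w)$-component, in the Euclidean norm.
\item[(c)] On $\Lambda_{X_0}\cap\Sigma$ the non-zero vectors of $E^{cu}\cap T\Sigma$ lie in the interior of the horizontal cone.
\end{enumerate}
Condition (b) can be met because this transition is a skew product over a local diffeomorphism. Conditions (b) and (c) persist for $X$ close to $X_0$.

\begin{definition}
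Let $T$ be one of the maps $T_i$ or $P$. A Borel subset $a$ of its domain is an \emph{$L$-set} if the following hold for all $z,z'\in a$.
\begin{enumerate}
\item[(H)] If the pair $z,z'$ is horizontal, then so is its image, and $|z-z'|\le L|Tz-Tz'|$.
\item[(V)] If the image pair is not horizontal, then $|Tz-Tz'|\le\frac12|z-z'|$.
\end{enumerate}
We require the same two properties for tangent vectors at points of $a$.
\end{definition}

These properties are preserved under composition, and the constants $L$ multiply. For a horizontal $d$-plane $E$, put $\Jac(T,E)=|\det(\pi\circ DT\circ(\pi|_E)^{-1})|$.

\begin{lemma}[Short transitions]\label{l-short}
Let $T$ be one of the maps $T_i$ or $P$, equal to $(G,H)$ for $X_0$. Let $K$ be a compact subset of the domain of $G$, and let $L\le1/(4\beta)$. Suppose that for $x,x'\in K$ and $y\in I$ we have
$$
|x-x'|\le L|G(x)-G(x')|,\qquad\kappa|H(x,y)-H(x',y)|\le\tfrac14|G(x)-G(x')|.
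$$
Then $K\times I$ is a $2L$-set for every $X$ close to $X_0$.
\end{lemma}
\begin{proof}
On $K\times I$ the map $T$ differs from $(G,H)$ by a map with an arbitrarily small Lipschitz constant $\eps$. Put $D=|G(x)-G(x')|$ and denote images by bars. Then
$$
|\bar x-\bar x'|\ge D-\eps|z-z'|,\qquad\kappa|\bar y-\bar y'|\le\tfrac14D+(\beta+\eps)|z-z'|.
$$
For a horizontal pair we have $|z-z'|\le LD$, and (H) follows. If the image pair is not horizontal, then $|\bar z-\bar z'|\le\frac14|\bar z-\bar z'|+(\beta+2\eps)|z-z'|$, and (V) follows. The proof for tangent vectors is the same.
\end{proof}

\subsection{Passing near the singularities}

\begin{lemma}[Long transitions]\label{l-long}
There is $C>0$ such that for $X$ close to $X_0$, for $0\le i\le d$, and for every integer $k\ge1$, the following properties hold.
\begin{enumerate}
\item[1.] The set $\{k-1<\tau_i\le k\}$ is a union of at most $Ck^d$ sets, each of which is a $Ce^{2\mu k}$-set for $T_i$.
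\item[2.] On this set $\Jac(T_i,E)\ge C^{-1}e^{(1-2\mu)k}$ for every horizontal $d$-plane $E$.
\item[3.] If $DT_i(v)$ is not horizontal, then $|d\tau_i(v)|\le C|v|$.
\item[4.] The map $T_i$ is defined at almost every point of each horizontal disc.
\end{enumerate}
\end{lemma}
\begin{proof}
For $k$ in any bounded range, the set $\{\tau_i\le k\}$ lies in a fixed compact subset of the domain of the unperturbed map. There parts 1--3 follow by continuity, and by Lemma~\ref{l-short} applied to finitely many small sets $K$. The map $T_0$ is defined everywhere. So assume that $i\ge1$ and that $k$ is large. The orbits in question enter $B_i$ through the entry face and stay in it for a time $t=k+O(1)$.

Lift $w$ to $\R^{d-1}$, so that $B_i$ becomes convex. On $B_i$ the matrix $DX$ is $\eps$-close to the constant diagonal matrix given by~\eqref{e-linear} and $\dot w=0$. Here $\eps$ is as small as we wish. Write vectors as $\Delta=(\Delta^h,\Delta^y)$, where $h=(s,u,w)$. We call $\|\Delta^y\|/\|\Delta^h\|$ the \emph{slope} of $\Delta$.

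\partn{1}
Divide $\{|u|\le r_0\}\subset\Sigma_i$ and the exit faces into finitely many products of a small cube with $I$. On each of them the transition to the entry face, respectively to $\Sigma_{i+1}$, is uniformly bi-Lipschitz. The first transition sends horizontal pairs to pairs of bounded slope. By (b), the second sends pairs of slope at most $1$ to horizontal pairs. Sort the points according to their initial cube, the integer part of $t$, and the lifted cube through which they exit. Since $w$ moves at bounded speed, there are at most $Ck^d$ classes.

Let $z\ne z'$ be in the same class. Let $\zeta,\zeta'$ be their entry points, and let $t$ and $t+\theta$ be the times they spend in $B_i$, where we assume $0\le\theta\le1$. Put
$$
\Delta(r)=X^{r+\theta}(\zeta')-X^r(\zeta),\qquad0\le r\le t.
$$
Thus $\Delta(t)$ is the difference of the two exit points. We have
$$
\Delta(0)=(\zeta'-\zeta)+(X^\theta(\zeta')-\zeta').
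$$
The first term has zero $s$-component. The second has norm at most $C\theta$ and $s$-component at least $\mu\theta/2$. Therefore
\begin{equation}\label{e-theta}
\theta+\|\Delta(0)-(\zeta'-\zeta)\|\le C\|\Delta^h(0)\|.
\end{equation}
It follows that there is $M>1$, independent of $\eps$, with the following properties.
\begin{enumerate}
\item[(i)] If $z,z'$ is horizontal, then $\Delta(0)$ has slope at most $M$ and $|z-z'|\le C\|\Delta^h(0)\|$.
\item[(ii)] If $\Delta(0)$ has slope larger than $M$, then $\theta+\|\Delta(0)\|\le C|z-z'|$.
\end{enumerate}

Take $\eps$ so that $n\eps(1+M)\le\mu$. By convexity, $\Delta$ solves a linear equation whose matrix is an average of values of $DX$. Hence
\begin{align*}
\tfrac d{dr}\log\|\Delta^h\|&\ge-2\mu&&\text{while the slope is at most }M,\\
\tfrac d{dr}\log\|\Delta^y\|&\le-\tfrac32&&\text{while the slope is at least }1.
\end{align*}
In particular, while the slope lies in $[1,M]$ its logarithm decreases at a rate at least~$1$. As $k$ is large, we may assume $t\ge\log M$.

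If $\Delta(0)$ has slope at most $M$, we conclude that $\Delta(t)$ has slope at most $1$ and that $\|\Delta^h(t)\|\ge e^{-2\mu t}\|\Delta^h(0)\|$. With (i), this proves (H). If the image pair is not horizontal, then $\Delta(t)$ has slope larger than $1$. So the slope is larger than $1$ at all times, and larger than $M$ at time $0$. By (ii) we get $|T_iz-T_iz'|\le Ce^{-t}|z-z'|$. This proves (V) for large $k$.

For a tangent vector $v$, let $\hat v$ be its image at the entry point $\zeta$, and let $\theta=dt(v)$. Then $\Delta(r)=DX^r(\hat v+\theta X(\zeta))$ satisfies~\eqref{e-theta}, with $|\theta|$ and $\hat v$ in place of $\theta$ and $\zeta'-\zeta$. The rest of the argument is unchanged.

\partn{2}
Let $\hat E$ be the image of $E$ at the entry point. The proof of (i) for tangent vectors is valid for every $\theta\in\R$. So $\hat E\oplus\R X$ is a graph over the $h$-space with slope at most $M$, and it remains so along the orbit. By Liouville's formula, its volume in the coordinates $h$ grows at a rate at least $1-\mu-n\eps(1+M)\ge1-2\mu$. The flow preserves $X$, which is uniformly transversal to the entry and exit faces. Part~2 follows.

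\partn{3}
In this case $|\theta|+\|\Delta(t)\|\le C|v|$, by (ii) and the proof of (V). The two transitions of bounded duration contribute at most $C(|v|+\|\Delta(t)\|)$ to $d\tau_i(v)$.

\partn{4}
The orbit of a point where $T_i$ is undefined enters $B_i$ and stays there. At the entry face, a horizontal disc becomes locally a graph over $(u,w)$ of slope at most $M$, if $M$ was taken large enough. Take two points of this graph with the same $w$, and let $\Delta(r)$ be the difference of their orbits. It starts in the cone where the remaining components have norm at most $M|\Delta^u|$. This cone is forward invariant in $B_i$, and inside it $|\Delta^u|$ grows exponentially. So at most one of the two points stays in $B_i$. We conclude by Fubini's theorem.
\end{proof}

Composing the transitions, we see that Lemma~\ref{l-long} also holds for $P$ and $\tau$, with $Ck^C$ sets in part~1.

\subsection{A summable partition}

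\begin{proposition}\label{p-partition}
There is $\rho\in(0,\frac14)$ with the following property. For every $X$ close to $X_0$ there are a countable partition $\sA$ of the domain of $P$, and positive numbers $J_a$ and $L_a\le\ell_a$ for $a\in\sA$, such that the following hold.
\begin{enumerate}
\item[1.] Each $a$ is an $L_a$-set, and on it $\Jac(P,E)\ge J_a$ for every horizontal $d$-plane $E$. The logarithms of $J_a$, $L_a$ and $\ell_a$ are $O(\tau)$ on $a$.
\item[2.] If $D$ is a horizontal disc of radius $r\le\rho$ centered at $z\in a$, then $P(D)$ contains a horizontal disc of radius $\min\{\rho,r/\ell_a\}$ centered at $P(z)$.
\item[3.] We have
\begin{equation}\label{e-sum}
\sum_{a\in\sA}J_a^{-1}\ell_a^{1/8}\,\Xi(L_a)\le\tfrac12.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
In the boxes $\|DX\|\le3$, so $|d\tau|\le Ce^{3\tau}$ by Lemma~\ref{l-orbits}. Hence $e^{-3\tau}$, extended by zero, is uniformly Lipschitz on $\Sigma$. So there is $c>0$ such that $\tau\le k+1$ on the $ce^{-3k}$-neighborhood of $\{\tau\le k\}$.

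Let $k_*$ be a large integer. For $k>k_*$ we partition $\{k-1<\tau\le k\}$ into at most $Ck^C$ sets $a$ given by Lemma~\ref{l-long}, and put
$$
L_a=Ce^{2\mu(k+1)},\qquad\ell_a=e^{3k}L_a,\qquad J_a=C^{-1}e^{(1-2\mu)k}.
$$
Since
$$
-(1-2\mu)+\tfrac18(3+2\mu)+2\mu(n-1)\le-\tfrac14,
$$
these sets contribute at most $\sum_{k>k_*}Ck^Ce^{-k/4}$ to~\eqref{e-sum}. Fix $k_*$, independently of $X$, so that this is at most $\frac14$. Fix $\rho<\min\{\frac14,ce^{-3k_*}\}$ smaller than the distance from the support of $\psi$ to the boundaries of the cells.

Now take $X$ closer to $X_0$, so that $\{\tau\le k_*+1\}\subset K\times I$ for a fixed compact set $K\subset\Omega$. Divide $\ov\Omega$ into $2^d$ cubes of side $\frac12$. On each of them the distances of $\R^d$ and of $\T^d$ agree. Divide the closure of each cell $Q$ into the $2^d$ corresponding preimages. This induces a finite partition of $\{\tau\le k_*\}$, where boundary points are assigned arbitrarily in a Borel way. For an element $a$ coming from $Q$, put $L_a=\ell_a=L_Q$ and $J_a=J_Q$. Part~1 follows from Lemma~\ref{l-short} and continuity, and part~3 from~\eqref{e-N}.

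For part~2, let $D'\subset D$ be the concentric disc of radius $rL_a/\ell_a$. By the choice of $c$ and $\rho$, for both kinds of elements $P$ is defined on $D'$, and (H) holds with constant $L_a$ for its tangent vectors. So $\pi\circ P\circ(\pi|_{D'})^{-1}$ is a local diffeomorphism whose inverse derivative has norm at most $L_a$. Lifting segments, we obtain an inverse branch on the cube of radius $\min\{\rho,r/\ell_a\}$ around $\pi(P(z))$.
\end{proof}

\section{Topological dynamics on the attractor}\label{s-topological}
In this section we prove Theorem~\ref{t-mixing}. For $X_0$ the point $(0,0)$ is a hyperbolic fixed point of $P$ of index $d$. Let $p$ be its continuation. We denote its invariant manifolds by $W^s(p),W^u(p)\subset\Sigma$, and those of its periodic orbit by $\cW^s,\cW^u$. Note that $\cW^u\subset\Lambda_X$.

By (H) and (V), the backward iterates of a non-horizontal vector grow exponentially. So the unstable manifolds of hyperbolic sets of $P$ have horizontal tangent vectors.

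\subsection{Pulling back vertical discs}

\begin{lemma}\label{l-pullback}
Let $\gamma$ be a vertical disc through $P(z)$. Then the component of $P^{-1}(\gamma)$ containing $z$ is a vertical disc, and $P$ contracts it by a factor at most $\frac12$.
\end{lemma}
\begin{proof}
By (H) this component has no non-zero horizontal tangent vector. The image of $P$ avoids the boundary of $\gamma$, so the component projects to $I$ by a local homeomorphism. By part~3 of Lemma~\ref{l-long}, $\tau$ stays bounded along any lift of a path of finite length in $I$. Since the sets $\{\tau\le k\}$ are compact, all such paths lift completely. As $I$ is simply connected, the projection is a homeomorphism. The contraction is given by (V).
\end{proof}

We call this disc the \emph{pull-back} of $\gamma$ through $z$. For $X_0$ the fiber over $0$ is a local stable manifold of $p$. So for $X$ close to $X_0$ the manifold $W^s(p)$ is a union of vertical discs, and all homoclinic points of $p$ are transversal.

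\subsection{The invariant manifolds of $p$}

\begin{proposition}\label{p-stable}
For $X$ close to $X_0$, every horizontal disc meets $W^s(p)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{l-preimages} there is a finite $\rho/2$-dense set of iterated preimages of $0$ by $F$. For $X_0$ the fibers over them lie in $W^s(p)$. For $X$ close to $X_0$ they persist as nearby vertical discs in $W^s(p)$. So every horizontal disc of radius $\rho$ meets $W^s(p)$.

Let $D$ be a horizontal disc of radius at most $\rho$, endowed with the Lebesgue measure of its base. By part~4 of Lemma~\ref{l-long}, almost every $z\in D$ has an infinite itinerary $a_0,a_1,\ldots$ in $\sA$. Consider the set of points of $D$ with given $a_0,\ldots,a_{k-1}$. By (H), all pairs in its image by $P^k$ are horizontal. So $\pi\circ P^k$ is injective on it, and its measure is at most $(J_{a_0}\cdots J_{a_{k-1}})^{-1}$. By~\eqref{e-sum},
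$$
\int_D(\ell_{a_0}\cdots\ell_{a_{k-1}})^{1/8}\le2^{-k}.
$$
Hence there is $z\in D$ for which $\ell_{a_0}\cdots\ell_{a_{k-1}}\to0$. Take a subdisc of $D$ centered at $z$, and apply part~2 of Proposition~\ref{p-partition} repeatedly. After finitely many steps we obtain a disc of radius $\rho$ inside an iterate of $D$.
\end{proof}

By the Inclination Lemma, the iterates of any horizontal disc therefore accumulate in the $C^1$ topology on every compact piece of $W^u(p)$.

\begin{lemma}\label{l-unstable}
For $X$ close to $X_0$, every vertical disc meets $W^u(p)$.
\end{lemma}
\begin{proof}
For $X_0$, the points whose backward orbit stays over $Q_0$ form a graph over $\Omega$ contained in $W^u(p)$. Over $[\frac18,\frac14]^d$ the map $F$ is linear, and its lift stretches this cube to a box with sides at least $2$. So $W^u(p)$ contains finitely many horizontal discs of radius $\frac14$, with compact closure in $W^u(p)$, whose centers project to a $\frac1{10}$-dense subset of $\T^d$. For $X$ close to $X_0$ these discs persist, and every vertical disc lies over the base of one of them.
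\end{proof}

\subsection{The open set $\cO$}\label{ss-O}
Points of $\Lambda_X$ have strong stable manifolds $W^{ss}$ tangent to $E^s$, whose compact parts vary continuously with the point and with $X$~\cite{HPS}. For $X_0$ the return time is constant on fibers, and the strong stable manifold of a point of $\Lambda_{X_0}\cap\Sigma$ contains its fiber. Define the phases $\vartheta^u$ on $\cW^u$ and $\vartheta^s$ on $\cW^s$, with values in $\R/\tau(p)\Z$, by
$$
z\in W^{uu}(X^{\vartheta^u(z)}(p)),\qquad z\in W^{ss}(X^{\vartheta^s(z)}(p)).
$$

Choose $x'\in(\frac18,\frac14)^d$ with $F(x')=0$. For $X_0$, let $z'$ be the point over $x'$ of the graph used in Lemma~\ref{l-unstable}. Then $\cW^u$ crosses $W^{ss}(p)$ transversally at $P(z')$. So for $X$ close to $X_0$ and $z\in W^u_{loc}(p)$ close to $p$, the manifold $W^{ss}(z)$ meets the continuation of this piece of $\cW^u$ at a point $h(z)$. The function
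$$
\Theta(z)=\vartheta^u(h(z))-\vartheta^u(z)
$$
is continuous in $(z,X)$.

\begin{lemma}\label{l-O}
Every neighborhood of $X_0$ contains a non-empty $C^1$ open set $\cO$ whose elements have the following properties.
\begin{enumerate}
\item[1.] The function $\Theta$ is not constant.
\item[2.] The singularities in $\bA$ are hyperbolic, and the set of their indices is $\{1,\ldots,d\}$. Every half orbit contained in a box converges to one of them.
\item[3.] The stable manifold of each of these singularities has a transversal intersection with $\cW^u$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the $0$-th piece, multiply $X_0$ by a function of $(s,x)$ that is close to $1$, and equal to $1$ away from the trajectory of $x'$. This leaves $P$ unchanged, and adds to $\tau$ a small function $\sigma(x)$ supported near $x'$. The return time is still constant on fibers, so $h$ is unchanged. The backward orbits of $z$ and of $P^{-1}(h(z))$ stay over $Q_0$, so the phases of these points are unchanged. Thus $\Theta(z)$ changes by $\sigma(\pi P^{-1}h(z))$. In this way we obtain $X_1$ arbitrarily close to $X_0$ satisfying part~1, which is an open condition.

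Let $\phi(w)=\sum_l\cos(2\pi w_l)$. For $\eps>0$ small, define $X_2$ by adding $\eps\chi(s)\nabla\phi(w)$ to $X_1$ in each of the pieces $1,\ldots,d$. The singularities in $B_i$ are the points with $s=u=0$, $y=0$ and $\nabla\phi(w)=0$. They are hyperbolic, and their indices take exactly the values $1,\ldots,d$. The function $u^2-s^2-\|y\|^2+\phi(w)$ increases strictly along all other orbits in $B_i$. So the singularities are the only chain recurrent points of $X_2$ in $B_i$. The chain recurrent set varies upper semicontinuously, and a hyperbolic singularity is robustly the maximal invariant set of a fixed neighborhood. Since limit sets are chain transitive, part~2 holds in a neighborhood of $X_2$.

For $X_2$, the stable manifold of the singularity in $B_i$ with coordinate $w_0$ contains the fiber $\{u=0,\ w=w_0\}$ of $\Sigma_i$. For $X_0$ this fiber contains the image of a fiber of $\Sigma$, because $\psi$ and the maps $f_l\bmod1$ are onto. By Lemma~\ref{l-unstable}, $\cW^u$ crosses it transversally at an interior point. There are finitely many such fibers, so the crossings persist for $X_2$ if it is close enough to $X_0$. This gives part~3 in a neighborhood of~$X_2$.
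\end{proof}

\subsection{Proof of Theorem~\ref{t-mixing}}
Let $X\in\cO$.

\partn{1}
We first show that $\cW^u$ is dense in $\Lambda_X$. Let $z\in\Lambda_X$, and suppose that its backward orbit crosses $\Sigma$ infinitely often. We may assume that $z\in\Sigma$. Pull back the fiber of $z$ along this orbit $k$ times. The resulting vertical disc meets $W^u(p)$ by Lemma~\ref{l-unstable}. So by Lemma~\ref{l-pullback} the point $z$ is within $2^{1-k}\kappa$ of $W^u(p)$, for every $k$.

In the remaining case, Lemmas~\ref{l-orbits} and~\ref{l-O} show that $z$ lies in the unstable manifold of a singularity. This manifold is contained in $\ov{\cW^u}$, by part~3 of Lemma~\ref{l-O} and the Inclination Lemma.

By Proposition~\ref{p-stable}, homoclinic points are dense in $\cW^u$. Hence $\Lambda_X$ is the homoclinic class of the orbit of $p$.

\partn{2}
Consider the set
$$
\bG=\{t\in\R/\tau(p)\Z\mid W^{uu}(X^t(p))\subset\ov{W^{uu}(p)}\}.
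$$
It is a closed subsemigroup of the circle, so it is either finite or the whole circle. By the Inclination Lemma, $\vartheta^s(z)-\vartheta^u(z)\in\bG$ for every homoclinic point $z$. If $z\in W^u_{loc}(p)$ is homoclinic, then so is $h(z)$, and $\vartheta^s(h(z))=\vartheta^s(z)$. As $\bG$ is a group, $\Theta(z)\in\bG$. Such points $z$ are dense, and $\Theta$ is continuous and not constant. So $\bG$ is the whole circle. By part~1, each $W^{uu}(X^t(p))$ is dense in $\Lambda_X$.

Let $U$ and $V$ be non-empty open subsets of $\Lambda_X$. Then $U$ contains a homoclinic point $z$, together with a neighborhood $D$ of $z$ in its strong unstable manifold. Given $t_k\to\infty$, pass to a subsequence so that $X^{t_k}(z)$ converges to a point $p'$ of the periodic orbit. By the Inclination Lemma the discs $X^{t_k}(D)$ accumulate on all of $W^{uu}(p')$, so they eventually meet $V$. Thus $X^t(U)\cap V\ne\emptyset$ for all large $t$. \qed

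\section{Blenders and robust tangencies}\label{s-wild}
In this section we prove Theorem~\ref{t-wild}. Throughout, $X$ is close to $X_0$.

\subsection{The horseshoes $K_j$}
Fix $1\le j\le d-1$, and use the coordinates $(x^+,x^-)$ of Subsection~\ref{ss-modified}. Put
$$
\bB=\{|x^+|\le\tfrac14,\ |x^-|\le5\delta\}\times I,\qquad S_b=R_{j,b}\times I\subset\bB.
$$
By~\eqref{e-affine}, $P$ stretches each $S_b$ across $\bB$ in the directions $x^+$, and contracts it strictly inside $\bB$ in the directions $(x^-,y)$. So the maximal invariant set $K_j$ of $\bigcup_bS_b$ is a horseshoe of index $j$. Let $q_j$ be its fixed point in $S_0$.

For a sequence $\omega=(b_1,b_2,\ldots)$, let $W_\omega$ be the set of $z\in\bB$ such that $P^{-k}(z)\in S_{b_k}$ for all $k\ge1$. These are the local unstable manifolds of $K_j$, and we call them \emph{leaves}. Each is a graph over $\{|x^+|\le\frac14\}$, depending continuously on $(\omega,X)$ in the $C^1$ topology. For $X_0$, on $W_\omega$ we have $x^-=\delta\sum_k(\frac34)^{k-1}b_k$.

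For $X_0$ the set $\bB\cap\{x^+=\bar q_j^{\,+}\}$ is a local stable manifold of $q_j$. So by~\eqref{e-cap} we have $\Gamma_j\times I\subset W^s(q_j)$. For $X$ close to $X_0$, it follows that $W^s(q_j)$ contains the image $Y_j$ of an embedding
$$
\Gamma_j\times I\to\Sigma,\qquad(t,y)\mapsto(\sigma_j(t,y),y),
$$
that is $C^1$ close to the inclusion. Thus $Y_j$ is a union of disjoint vertical discs $\gamma_t$, for $t\in\Gamma_j$.

A vertical disc will be called \emph{central} if it lies in $\{|x^+|\le\frac18,\ |x^-|\le3\delta\}$. The discs $\gamma_t$ are central.

\begin{lemma}\label{l-blender}
\
\begin{enumerate}
\item[1.] If $\gamma$ is a central disc on which $|x^--\delta b|\le2.1\delta$, then $P^{-1}(\gamma)\cap S_b$ is a central disc.
\item[2.] Every central disc meets a leaf.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{e-affine}, a point of $P^{-1}(\gamma)\cap S_b$ satisfies $|\bN^+(x^+-c^+)|\le\frac17$ and $|x^-|\le2.9\delta$. The pull-back of $\gamma$ through it has diameter at most $\delta/50$. So it stays in $S_b$ and is central. Each such pull-back has one point with $y=0$. The graph $P(R_{j,b}\times\{0\})$ has horizontal tangent vectors and meets $\gamma$ exactly once. So there is exactly one pull-back, which proves part~1.

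Every central disc satisfies the hypothesis of part~1 for some $b$. So it can be pulled back indefinitely, through sets $S_{b_1},S_{b_2},\ldots$. The forward images of these pull-backs are nested compact subsets of the original disc. Their common point lies on $W_{(b_1,b_2,\ldots)}$.
\end{proof}

\subsection{Folds}\label{ss-folds}
Now take $j=d-1$, so that $x^-=x_d$ and $b\in\{-1,0,1\}$. Write the leaf $W_b=W_{(b,0,0,\ldots)}$ as $x^-=g_b(x^+)$, $y=h_b(x^+)$. We may assume that $|g_b-\delta b|\le\delta/100$ and $|Dg_b|\le1$. As leaves have horizontal tangent vectors, $\kappa|Dh_b|\le1$. By the contraction principle, a central disc $\gamma$ has a unique point with $y=h_b(x^+)$. Let $\eps_b(\gamma)$ be the value of $x^--g_b(x^+)$ at this point. This number depends continuously on $\gamma$, and vanishes exactly when $\gamma$ meets $W_b$. Moreover,
\begin{equation}\label{e-level}
|x^--\delta b-\eps_b(\gamma)|\le\delta/20\qquad\text{on }\gamma.
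\end{equation}

A \emph{fold} is a continuous family of pairwise disjoint central discs, indexed by a non-degenerate compact interval, whose two extreme members meet $W_0$.

\begin{lemma}\label{l-fold}
Every fold has a subfamily, indexed by a subinterval, whose pull-back through some $S_b$ is a fold.
\end{lemma}
\begin{proof}
Note that $P^{-1}(W_b)\subset W_0\cap S_b$. If $|\eps_0|\le2\delta$ on the whole family, then by~\eqref{e-level} and Lemma~\ref{l-blender} its pull-back through $S_0$ is a fold.

Otherwise $b\eps_0>2\delta$ on some member, for $b=1$ or $b=-1$. By~\eqref{e-level}, $b\eps_b$ is positive on this member and negative on the two extreme ones. Restrict the family to the closure of a component of $\{b\eps_b>0\}$. The new extreme members meet $W_b$, and on all the members $-\delta/20\le b(x^--\delta b)\le2\delta$. By Lemma~\ref{l-blender}, the pull-back through $S_b$ is a fold.
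\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-wild}]
The set $\Gamma_{d-1}$ is an arc of a circle. The coordinate $x_d$ is negative at its ends and positive at its midpoint. So $\eps_0(\gamma_t)$ changes sign twice, and the family $(\gamma_t)$ contains a fold. Applying Lemma~\ref{l-fold} repeatedly, we obtain nested parameter intervals $J_k$ and a sequence $\omega=(b_1,b_2,\ldots)$. For every $t\in\bigcap_kJ_k$ the disc $\gamma_t$ meets $W_\omega$. The two discs given by the endpoints of $J_k$ meet the leaf $W_{\omega_k}$, where $\omega_k=(b_1,\ldots,b_k,0,0,\ldots)$.

The compact manifolds $W_\omega$ and $Y_{d-1}$ have complementary dimensions. Suppose that they are transversal. Then their intersection is finite, so $\bigcap_kJ_k$ is a single point $t$. Hence $W_{\omega_k}\cap Y_{d-1}$ contains two distinct points that converge, as $k\to\infty$, to the unique point of $W_\omega\cap\gamma_t$. Since $W_{\omega_k}\to W_\omega$ in the $C^1$ topology, their normalized differences accumulate on a unit vector tangent to both $W_\omega$ and $Y_{d-1}$. This is a contradiction.
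\end{proof}

\section{Periodic orbits}\label{s-periodic}
In this section we prove Theorem~\ref{t-periodic}. The blenders easily give a dense set of intersections between $W^s(q_j)$ and $W^u(K_j)$. The main point is to find transversal ones for $j=1$ without perturbing $X$. We do this by a degree argument on the cap $\Gamma_1$.

\subsection{Line fields on horizontal discs}
Consider the cones
$$
\cK=\{v\in\R^d\times\R^m\mid |v|=|v_1|\},\qquad\cC=\{v\in\R^d\mid v_d=-|v|\}.
$$
Recall that $F=\bN$ on $Q_0$ and that $N_1>\cdots>N_d$. So for $X$ close to $X_0$, at points over $Q_0$ we have $DP(\cK)\subset\cK$, and
\begin{equation}\label{e-cone}
v\text{ horizontal and }\pi(v)\notin\cC\quad\Longrightarrow\quad\pi(DP(v))\notin\cC.
\end{equation}

\begin{lemma}\label{l-linefield}
Let $\xi$ be a continuous non-vanishing vector field tangent to a horizontal disc $D$. Then there are $z\in D$ and $k\ge0$ such that $P^k(z)\in Y_1$ and $DP^k(\xi(z))$ is not tangent to $Y_1$.
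\end{lemma}
\begin{proof}
By Proposition~\ref{p-stable}, after iterating we may assume that $D$ contains a point $z_0$ of $W^s_{loc}(p)$. Changing the sign of $\xi$ and shrinking $D$ if necessary, we may assume that $\pi(\xi)$ avoids $\cC$. For large $k$, the map $P^k$ sends a neighborhood of $z_0$ in $D$ onto a horizontal disc $D'$ over $\{|x|<\frac14\}$, and the earlier iterates of this neighborhood stay over $Q_0$. Let $\xi'$ be the image of $\xi$ on $D'$. By~\eqref{e-cone}, $\pi(\xi')$ avoids $\cC$.

For $t\in\Gamma_1$ let $\iota(t)$ be the projection of the point $\gamma_t\cap D'$. Horizontal discs have bounded slope. So for $X$ close to $X_0$ the embedding $\iota$ is $C^1$ close to the inclusion, uniformly in $D'$. Suppose that $\xi'$ is tangent to $Y_1$ at all points of $Y_1\cap D'$. Then $\pi(\xi')$ pulls back by $\iota$ to a continuous non-vanishing tangent field on the hemisphere $\Gamma_1\cap\{x_d\ge0\}$.

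A non-vanishing vector field on a closed disc points in the direction of the outward normal at some boundary point. Otherwise it would be homotopic along the boundary to the inward normal, which has non-zero degree. Along the boundary of the hemisphere the outward normal is $-e_d$, which lies in the interior of $\cC$. So $\pi(\xi')\in\cC$ at some point, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t-periodic}}
Let $X\in\cO$, and let $D_*\subset\{|x|<\delta\}$ be a small neighborhood of $p$ in $W^u_{loc}(p)$. By Theorem~\ref{t-mixing}, a closed invariant set that contains $D_*$ contains $\Lambda_X$.

\partn{1}
Suppose that $z\in D_*$ has an iterate in $Y_j$. By Lemma~\ref{l-pullback}, $z$ lies on a vertical disc $\gamma\subset W^s(q_j)$. Pull back $\gamma$ along the backward orbit of $z$ a number $k\ge1$ of times. The resulting disc is central, so by Lemma~\ref{l-blender} it meets a leaf of $K_j$ at some point $w_k$. The points
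$$
z_k=P^k(w_k)\in\gamma\cap W^u(K_j)
$$
converge to $z$.

\partn{2}
Take $j=1$. The matrix $DP(p)$ has a simple eigenvalue close to $N_1$ that dominates the others. Its eigenline lies in $\cK$, and the complementary invariant hyperplane meets $\cK$ only at $0$. By the usual cone argument, for $z\in D_*$ the set
$$
E^{uu}(z)=\bigcap_{k\ge0}D_{P^{-k}(z)}P^k(\cK)
$$
is a line tangent to $D_*$, which depends continuously on $z$. By Lemma~\ref{l-linefield}, there is a dense set of points $z\in D_*$ that have an iterate in $Y_1$ and at which $E^{uu}(z)$ is transversal to $W^s(q_1)$.

Fix such a point. The tangent line to the leaf at $w_k$ lies in $\cK$, and the orbit of $w_k$ stays over $Q_0$ until time $k$. So the tangent lines to $W^u(K_1)$ at $z_k$ converge to $E^{uu}(z)$. Hence, for large $k$, the intersection with $W^s(q_1)$ at $z_k$ is transversal. Every leaf is a $C^1$ limit of leaves contained in $W^u(q_1)$. So $z_k$, and therefore $z$, belongs to the homoclinic class of $q_1$. This proves the first assertion.

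\partn{3}
Let $1\le j\le d-1$. By Proposition~\ref{p-stable} and Lemma~\ref{l-unstable}, the points with an iterate in $Y_j$ are dense in $D_*$. By part~1, the orbits of the points of $W^s(q_j)\cap W^u(K_j)$ are dense in $\Lambda_X$. If such a point lies in $K_j$, it is a limit of periodic points of index $j$. If not, its orbit under $P$ accumulates only on $K_j$. Then an arbitrarily small perturbation in a flow box makes the intersection transversal, and the point becomes a limit of hyperbolic periodic points of index $j$.

Given an open ball $V$, consider the set of $X\in\cO$ for which one of the following holds: $\Lambda_X$ is disjoint from $\ov V$, or $\Lambda_X$ contains a hyperbolic periodic orbit of index $j$ that meets the concentric ball of twice the radius. This set is open, and we have just shown that it is dense. To finish, intersect these sets over $j$ and over a countable basis of balls. The case $j=d$ is given by Theorem~\ref{t-mixing}. \qed

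\section{The physical measure}\label{s-physical}
In this section we prove Theorem~\ref{t-physical}. Fix $X\in\cO$. For an invariant probability measure $\nu$ on $\Lambda_X$, let $h(\nu)$ be its entropy for $X^1$, and put
$$
\lambda^{cu}(\nu)=\int\log|\det DX^1|_{E^{cu}}|\,d\nu>0.
$$
We use the following results about a diffeomorphism $f$ of a compact manifold. They apply to $X^1$ after extending $X$ from a neighborhood of $\bA$ to a sphere.
\begin{enumerate}
\item[(A)] Let $f$ be $C^1$, and let $\Lambda$ be a compact invariant set with a dominated splitting $E\oplus E'$. For Lebesgue almost every point whose limit set lies in $\Lambda$, every accumulation point $\nu$ of its time averages satisfies $h_\nu(f)\ge\int\log|\det Df|_{E'}|\,d\nu$. See~\cite[Theorem~F]{CYZ}.
\item[(B)] The entropy is at most the integral of the sum of the positive Lyapunov exponents~\cite{R}. If $f$ is $C^2$ and equality holds, then the measure is SRB: its conditional measures on unstable manifolds are equivalent to volume~\cite{LY}.
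\item[(C)] If $f$ is $C^2$, then the holonomy along Pesin stable manifolds is absolutely continuous~\cite{PS}.
\end{enumerate}

\subsection{Measures of large entropy are hyperbolic}

\begin{proposition}\label{p-entropy}
Let $\nu$ be an ergodic measure of the flow on $\Lambda_X$ such that $h(\nu)\ge\lambda^{cu}(\nu)$. Then $\nu$ has $d$ positive Lyapunov exponents, and $h(\nu)=\lambda^{cu}(\nu)$.
\end{proposition}
\begin{proof}
Since $h(\nu)>0$, the measure does not sit on a singularity. By Lemmas~\ref{l-orbits} and~\ref{l-O}, it is the suspension of an ergodic $P$-invariant probability measure $\bar\nu$ with $\int\tau\,d\bar\nu<\infty$. Regard $J_a$, $L_a$ and $\ell_a$ as functions $J$, $L$ and $\ell$ on $\Sigma$. Their logarithms are integrable. The planes $E=E^{cu}\cap T\Sigma$ are invariant and horizontal. The logarithm of $\Jac(P,E)$ differs by a bounded coboundary from that of the volume expansion of $E^{cu}$ over one return. So Abramov's formula and the hypothesis give
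\begin{equation}\label{e-lower}
h_{\bar\nu}(P)\ge\int\log\Jac(P,E)\,d\bar\nu\ge\int\log J\,d\bar\nu.
\end{equation}

\partn{1}
We claim that
\begin{equation}\label{e-upper}
h_{\bar\nu}(P)\le H_{\bar\nu}(\sA)+\int\log\Xi(L)\,d\bar\nu.
\end{equation}
Let $\sQ$ be the partition of $\Sigma$ by a grid of cubes of side $\eps$ for the norm $|\cdot|$, where $1/\eps$ is a large integer. Choose $i_0$ with $2^{-i_0}\le\eps$. Let $(z_i)$ and $(z_i')$ be two orbits with the same itinerary $a_0,\ldots,a_{k-1}$, and let $i_0\le i<k$. If the pair $z_i,z_i'$ is horizontal, then $|z_i-z_i'|\le L_{a_i}|z_{i+1}-z_{i+1}'|$. If it is not, then no earlier pair is horizontal, and (V) gives $|z_i-z_i'|\le2^{-i}\le\eps$.

Thus, once the element of $\sQ$ containing $z_{i+1}$ is known, $z_i$ is confined to a set of diameter at most $\max\{1,L_{a_i}\}\eps$. Such a set meets at most $\Xi(L_{a_i})$ elements of $\sQ$. So the number of $\sQ$-itineraries of $z_0,\ldots,z_k$ compatible with $a_0,\ldots,a_{k-1}$ is at most
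$$
(\#\sQ)^{i_0+1}\prod_{i<k}\Xi(L_{a_i}).
$$
It follows that $h_{\bar\nu}(P,\sQ)$ is bounded by the right hand side of~\eqref{e-upper}. Letting $\eps\to0$ proves the claim.

\partn{2}
By~\eqref{e-sum} and Jensen's inequality,
$$
H_{\bar\nu}(\sA)+\int\log\big(J^{-1}\ell^{1/8}\,\Xi(L)\big)\,d\bar\nu\le-\log2.
$$
Together with~\eqref{e-lower} and~\eqref{e-upper}, this yields
$$
\int\log L\,d\bar\nu\le\int\log\ell\,d\bar\nu\le-8\log2.
$$
By (H) and the ergodic theorem, the $d$ exponents of $P$ along $E$ are positive. The remaining exponent in $E^{cu}$ is the zero exponent of the flow direction. So the sum of the positive exponents of $\nu$ is $\lambda^{cu}(\nu)$, and (B) gives $h(\nu)\le\lambda^{cu}(\nu)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t-physical}}
Assume that $X$ is of class $C^2$.

\partn{1}
Let $\nu$ be ergodic with $h(\nu)=\lambda^{cu}(\nu)$. By Proposition~\ref{p-entropy} and (B), it is a hyperbolic SRB measure with unstable manifolds of dimension $d$. Let $Z_\nu$ be the set of Lyapunov regular points that lie in both the basin and the support of $\nu$. This set is invariant and has full measure. Take a typical local unstable manifold and project it to $\Sigma$ along the flow. By condition (c) of Section~\ref{s-return}, we obtain a horizontal disc almost all of whose points are in $Z_\nu$.

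By Proposition~\ref{p-stable}, its iterates contain discs with the same property that converge to $W^u_{loc}(p)$ in the $C^1$ topology. Hence the support of $\nu$ contains $\ov{\cW^u}=\Lambda_X$.

Let $\nu'$ be another such measure. Take discs as above for $\nu$ and $\nu'$, both very close to $W^u_{loc}(p)$, and thicken them along the flow. They lie in $\Lambda_X$, where strong stable manifolds have uniform size. So the strong stable holonomy maps an open subset of the first into the second. Basins are saturated by strong stable manifolds, so by (C) the basins of $\nu$ and $\nu'$ intersect. Thus $\nu=\nu'$.

\partn{2}
For almost every $z\in\bA$, by (A), each accumulation point $\nu_1$ of the time averages of $z$ under $X^1$ satisfies $h\ge\lambda^{cu}$. The accumulation points of the time averages under the flow have the form $\hat\nu=\int_0^1X^t_*\nu_1\,dt$, and so they satisfy the same inequality. By Proposition~\ref{p-entropy}, every ergodic measure satisfies $h\le\lambda^{cu}$. Both $h$ and $\lambda^{cu}$ are the averages of their values on ergodic components. So almost every ergodic component of $\hat\nu$ satisfies $h=\lambda^{cu}$. Therefore the measure $\nu$ of part~1 exists, and $\hat\nu=\nu$. This shows that $z$ lies in the basin of $\nu$. \qed

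\end{document}
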